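# Efficiency in the inconsistency regime: The optimal variance in missing data models with a general link

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the mean of an outcome that is missing at random, with a linear outcome model, a generalized linear propensity model, and Gaussian covariates of known covariance whose number $p$ is proportional to the sample size $n$. Neither nuisance model can be learned, yet the mean is known to be estimable at the rate $n^{-1/2}$. We determine the smallest possible asymptotic variance and construct an estimator that attains it, with consistent standard errors. The link may be any regular increasing function; log-concavity is not assumed. The variance is governed by the minimizer of a potential on $2\times2$ matrices. The result holds whenever that minimizer is unique, which is the case for all but countably many limits of $n/p$. Exceptional ratios exist for some links, but not for the logistic or probit link. The main tool is a central limit theorem for a posterior distribution that need not be log-concave.

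## 1 Introduction

We observe $n$ independent copies of $(x,a,ay)$, where
$$
x\sim N(\mu_x,\Sigma),\qquad y=\theta_{\rm out,0}+\langle x,\theta_{\rm out}\rangle+\varepsilon,\qquad \mathbb P(a=1\mid x)=\pi(\theta_{\rm prop,0}+\langle x,\theta_{\rm prop}\rangle),
\tag{1}
$$
and $\varepsilon\sim N(0,\sigma^2)$ is independent of $(x,a)$. The link $\pi$ and the $p\times p$ matrix $\Sigma\succ0$ are known, and everything else is unknown. The target is $\mu_{\rm out}=\mathbb Ey$.

### 1.1 From consistency to efficiency

When $n/p\to\alpha\in(0,\infty)$, the coefficient vectors cannot be estimated consistently. Celentano and Wainwright [6, Theorem 1] proved that $\mu_{\rm out}$ nevertheless can be, even for $n<p$. They left the rate open. Chen, Liu and Mukherjee [8] then obtained a $\sqrt n$-consistent, asymptotically normal estimator by the method of moments.

This settles the rate but not the variance. The classical efficiency theory does not apply, because its influence function involves nuisance parameters that cannot be learned. We give the replacement:

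- an explicit variance $v_*$, and an estimator whose error is asymptotically $N(0,v_*/n)$ (Theorem 1);
- a matching local minimax lower bound over all estimators (Theorem 2).

We allow general links, as [6] does. Without log-concavity, the posterior distribution of the coefficients can undergo phase transitions as $\alpha$ varies (Proposition 1), and the usual convexity-based concentration inequalities are unavailable. We replace them by two estimates that hold for every link at most sample sizes. We then pass from those sample sizes to the given one.

### 1.2 Related literature

Yadlowsky [18] and Jiang et al. [12] computed the variances of classical estimators when least squares is feasible. Lu [13] shows that for $p>n$ an unknown covariance can rule out the rate $n^{-1/2}$ for linear functionals.

Dicker and Erdogdu [10] used rotational invariance to apply a random-effects likelihood to fixed coefficients in linear regression, and we follow this idea. Our potential is the replica-symmetric potential of Barbier et al. [3], in the matrix form of Aubin et al. [2]. We give a separate proof of the corresponding information formula. It uses the idea of Chen, Mourrat and Xia [7] that convexity selects the right solution of a Hamilton–Jacobi equation.

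We also use the cavity method [17], pinning [14], and leave-one-out stability [4]. Sáenz and Sur [16] apply cavity arguments to log-concave posteriors in generalized linear models. Fluctuation results for spiked matrix models appear in [5, 11]. Our use of a differential equation for a characteristic function follows [11].

### 1.3 Outline of paper

Section 2 defines the bound and the estimator, and Section 3 states the guarantees. Section 4 derives them from a limit theorem for the posterior. Section 5 discusses what remains open. The technical arguments are in Appendices A–C.

### 1.4 Notation

We write $|\cdot|$ for the Euclidean or Frobenius norm, $\|\cdot\|_r$ for the $L^r$ norm, and $\preceq$ for the semidefinite order. A quadratic form and its symmetric bilinear form share one symbol. The letter $G$ denotes a standard Gaussian variable or vector. Constants $C$ do not depend on $n$.

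## 2 Efficient estimation in the inconsistency regime

### 2.1 Reduction to six parameters

By whitening, we take $\Sigma=I$. Set
$$
\gamma=|\theta_{\rm prop}|,\qquad b=\langle\theta_{\rm prop},\theta_{\rm out}\rangle/\gamma,\qquad \tau=(|\theta_{\rm out}|^2-b^2)^{1/2},\qquad\lambda=(b,\tau)^\top,
$$
and $\mu_{\rm prop}=\theta_{\rm prop,0}+\langle\mu_x,\theta_{\rm prop}\rangle$. Choose a $p\times2$ matrix $O$ with orthonormal columns such that $\theta_{\rm prop}=\gamma Oe_1$ and $\theta_{\rm out}=O\lambda$. Then $z=O^\top(x-\mu_x)$ is standard Gaussian, and
$$
\mathbb P(a=1\mid z)=\pi(\mu_{\rm prop}+\gamma z_1),\qquad y=\mu_{\rm out}+\lambda\cdot z+\varepsilon .
$$
The law of the response $o=(a,ay)$ given $z$ thus depends only on $\vartheta=(\mu_{\rm out},\mu_{\rm prop},\sigma,\gamma,b,\tau)$. Let $f_\vartheta(o\mid z)$ be its density with respect to a point mass on $\{a=0\}$ plus Lebesgue measure on $\{a=1\}$. In growth bounds we read $y=0$ when $a=0$. Put $\ell=\log f$, write $\nabla\ell$ for its gradient in $z$, and define
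$$
\mathbf s=\big(\partial_{\mu_{\rm out}}\ell,\ \partial_{\mu_{\rm prop}}\ell,\ \partial_\sigma\ell,\ (z_k\partial_{z_l}\ell)_{k,l\le2}\big)\in\mathbb R^7 .
$$

### 2.2 The potential and the bound

For $V$ in $\mathcal V=\{0\preceq V\preceq I_2\}$, put $Q=I-V$ and consider the two-dimensional model
$$
\omega\sim N(0,Q),\qquad z=\omega+V^{1/2}G,\qquad o\sim f(\cdot\mid z).
\tag{2}
$$
Here $\omega$ is the part of the index $z$ that the other observations can predict. Write $\mathsf E$ for expectation in (2), and $\bar\varphi=\mathsf E[\varphi\mid\omega,o]$. Define
$$
Z(o\mid\omega)=\mathbb Ef(o\mid\omega+V^{1/2}G),\qquad g=\nabla_\omega Z/Z,\qquad H=\nabla^2_\omega Z/Z,
$$
$$
A(V)=\mathsf E[gg^\top],\qquad h(V)=\mathsf E[\ell-\log Z].
$$
The potential is
$$
\Psi_\alpha(V)=\alpha h(V)+\tfrac12(\operatorname{tr}V-\log\det V-2).
$$
We call $\alpha$ *critical* for $\vartheta$ if $\Psi_\alpha$ has more than one minimizer in $\mathcal V$. Every minimizer is interior (Appendix A.1) and satisfies
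$$
V^{-1}=I+\alpha A(V),\qquad\text{equivalently}\qquad Q=\alpha AV .
\tag{3}
$$

At a minimizer, define a quadratic form in $w\in\mathbb R^7$ and a symmetric $2\times2$ matrix $\Delta$:
$$
\mathcal I(w,\Delta)=\mathsf E\big(w\cdot\bar{\mathbf s}+\tfrac12\operatorname{tr}(\Delta H)\big)^2-\tfrac\alpha2\operatorname{tr}(\Delta A\Delta A).
$$
The first term is the Fisher information of the errors-in-variables model (2), with its error covariance treated as unknown. The second term is the high-dimensional correction.

Let $(w^*,\Delta^*)$ solve $\mathcal I((w^*,\Delta^*),(w,\Delta))=w_1$ for all $(w,\Delta)$. The efficiency bound and its influence function are
$$
v_*=w_1^*+\lambda^\top Q\lambda,\qquad
\varphi_*(z,o)=w^*\cdot\mathbf s+\tfrac12z^\top\Delta^*\nabla\ell+\lambda^\top(z-V\nabla\ell).
\tag{4}
$$

### 2.3 Three-stage construction

1. Compute the moment estimate of $\vartheta$ from Appendix A.3, and round it to a grid of mesh $n^{-1/2}$. Call the result $\tilde\vartheta$.
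2. Put $x_i'=x_i-\bar x+n^{-1/2}G$, with one independent vector $G\sim N(0,I_p)$. Let $\langle\cdot\rangle$ denote expectation under the density on $W\in\mathbb R^{p\times2}$ proportional to $e^{-p|W|^2/2}\prod_if_{\tilde\vartheta}(o_i\mid W^\top x_i')$.
3. Evaluate (4) at $\tilde\vartheta$ and $\alpha=n/p$, using any minimizer. Call the resulting variance $\hat v$, and set
$$
\hat\mu=\tilde\mu_{\rm out}+\frac1n\sum_{i=1}^n\big\langle\varphi_*(W^\top x_i',o_i)\big\rangle .
$$

If a step is undefined, return zero; this has vanishing probability.

## 3 Theoretical guarantees

### 3.1 Assumptions

**(A1)** The link $\pi:\mathbb R\to(0,1)$ is strictly increasing and twice continuously differentiable. Both $F=\log\pi$ and $F=\log(1-\pi)$ satisfy $|F(\eta)|\le C(1+\eta^2)$ and $|F'(\eta)|+|F''(\eta)|\le Ce^{C|\eta|}$.

**(A2)** We have $n/p\to\alpha\in(0,\infty)$ and $\vartheta_n\to\vartheta$. The limit satisfies $\sigma,\gamma,\tau>0$, and $\alpha$ is not critical for $\vartheta$.

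Condition (A1) covers the probit link and every link allowed in [6] whose second derivative is continuous. Nothing is assumed about $\mu_x$, the conditioning of $\Sigma$, or the directions of the coefficient vectors.

### 3.2 Efficiency under proportional asymptotics

**Theorem 1.** *Under (A1) and (A2), the form $\mathcal I$ is nonsingular. Along any sequence of models (1) with parameters $\vartheta_n$,*
$$
\sqrt n(\hat\mu-\mu_{\rm out})\Rightarrow N(0,v_*),\qquad \hat v\to v_*\ \text{ in probability}.
$$

Hence $\hat\mu\pm1.96\sqrt{\hat v/n}$ is an asymptotic 95% confidence interval.

**Theorem 2.** *Assume (A1) and (A2). Let $\mathcal M_n(K)$ consist of all models (1) whose parameter lies within $K/\sqrt n$ of $\vartheta$. For every sequence of estimators $\check\mu$ and every continuous even loss $L\ge0$ that is nondecreasing on $[0,\infty)$,*
$$
\lim_{K\to\infty}\liminf_{n\to\infty}\sup_{\mathcal M_n(K)}\mathbb E\,L\big(\sqrt n(\check\mu-\mu_{\rm out})\big)\ \ge\ \mathbb E\,L(\sqrt{v_*}\,G).
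$$

By Theorem 1, $\hat\mu$ achieves equality for every bounded such loss. The supremum includes all covariate means. For estimators invariant under translation of the covariates, it may be restricted to $\mu_x=0$.

Put $\pi_k=\mathbb E[az_1^k]$.

**Proposition 1.** *Assume (A1) and $\sigma,\gamma,\tau>0$.*

*(a) For each $\vartheta$, at most countably many ratios are critical.*

*(b) If $\log\pi$ and $\log(1-\pi)$ are concave, no ratio is critical.*

*(c) For some $\pi$ and $\vartheta$, a critical ratio exists.*

*(d) As $\alpha\to\infty$, $v_*$ tends to the fixed-dimensional Cramér–Rao bound $|\lambda|^2+\sigma^2\pi_2/(\pi_0\pi_2-\pi_1^2)$.*

*(e) If $b\ne0$, then $v_*$ is bounded uniformly over non-critical $\alpha$.*

The second-order statistics used by moment methods have variance of order $1/n+p/n^2$. Part (e) shows that, in the presence of confounding, the factor $p/n$ need not be paid.

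## 4 Proofs

### 4.1 Exact asymptotics for the posterior

We work first in a *random-coefficient model* $P_\vartheta$. The matrix $W\in\mathbb R^{p\times2}$ has independent $N(0,1/p)$ entries, and the $x_i$ are independent $N(0,I_p)$ vectors. Given these, $z_i=W^\top x_i$ and $o_i\sim f_\vartheta(\cdot\mid z_i)$ independently. Brackets denote conditional expectation given the data $(x_i,o_i)_{i\le n}$, and $m=\langle W\rangle$. Integration by parts in $W$ gives
$$
pm=\sum_ix_i\langle\nabla\ell_i\rangle^\top,\qquad
\langle NF\rangle=\langle W^\top\nabla_WF\rangle,\quad\text{where } N=p(W^\top W-I)-\sum_iz_i\nabla\ell_i^\top .
\tag{5}
$$

Call $\varphi(z,o)$ *tame* if it is continuous and bounded by $Ce^{C(|z|+|y|)}$. Call $s$ *admissible* if $s$ and $\nabla_zs$ are tame and $s$ is the sum of a linear function of $z$ and a function with conditional mean zero given $z$. These functions may depend continuously on $\vartheta_n$, with uniform bounds.

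For $\beta=(c,\Delta)$, with $c\in\mathbb R^{2\times2}$ and $\Delta$ symmetric, define
$$
\bar u_\beta=\overline{z^\top c\nabla\ell}+\tfrac12\operatorname{tr}(\Delta H),\qquad
\mathcal G(\beta)=\mathsf E\bar u_\beta^2+\frac{|c+c^\top+\Delta|^2}{2\alpha}-\frac\alpha2\operatorname{tr}(\Delta A\Delta A).
$$
The form $\mathcal G$ is nonsingular at every minimizer of $\Psi_\alpha$ (Appendix A.2). Define $\beta(s)$ and a symmetric bilinear form $\Gamma$ by
$$
\mathcal G(\beta(s),\beta')=-\mathsf E[\bar s\,\bar u_{\beta'}]\ \text{ for all }\beta',\qquad
\Gamma(s,s')=\mathsf E[(\bar s+\bar u_{\beta(s)})\bar s'] .
\tag{6}
$$

**Theorem 3.** *Assume (A1) and (A2). Let $s$ be admissible and $S=\sum_{i\le n}s(z_i,o_i)$. Under $P_{\vartheta_n}$,*
$$
\big\langle e^{\mathrm i(S-\langle S\rangle)/\sqrt n}\big\rangle\to e^{-(\mathsf Es^2-\Gamma(s,s))/2}\quad\text{in probability}.
$$

Appendix C contains the proof. Since $S/\sqrt n\Rightarrow N(0,\mathsf Es^2)$, it follows that $\langle S\rangle/\sqrt n\Rightarrow N(0,\Gamma(s,s))$.

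The matrix $N$ can be adjoined. For a fixed matrix $D$, put $N_D=\operatorname{tr}(D^\top N)$ and $\phi(k)=\langle e^{\mathrm i(S-\langle S\rangle+kN_D)/\sqrt n}\rangle$. By the law of large numbers given $W$, the quantity $n^{-1}\operatorname{tr}(D^\top W^\top\nabla_W(S+kN_D))$ converges in $L^1$ to a constant $k_1+kk_2$. Thus (5) gives $\phi'(k)=-(k_1+kk_2)\phi(k)+o_{L^1}(1)$. Integrating and using the Cramér–Wold device, we obtain the following.

> **(CLT)** For finitely many admissible functions, the posterior law of $(S-\langle S\rangle,N)/\sqrt n$ converges in probability to a fixed centered Gaussian law. Hence these variables and the $\langle S\rangle/\sqrt n$ have a joint Gaussian limit. In that limit, $\langle S\rangle/\sqrt n$ has covariance $\Gamma(s,s')$ with $S'/\sqrt n$ and is independent of $N/\sqrt n$.

### 4.2 Likelihood expansions

Perturb $\vartheta_n$ to $\vartheta_n+\zeta/\sqrt n$, and give $x_i$ the conditional mean $W\varrho/\sqrt n$, where $\varrho\in\mathbb R^2$. With $s=\zeta\cdot\partial_\vartheta\ell+\varrho\cdot z$, a Taylor expansion shows that the likelihood ratio of $(W,\text{data})$ is $\exp(S/\sqrt n-\mathsf Es^2/2)+o_P(1)$.

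This ratio and its limit both have mean one, so it is uniformly integrable. We may therefore take its posterior mean using (CLT). The log-likelihood ratio of the data is
$$
(\zeta,\varrho)\cdot\Xi_n(\vartheta_n)-\tfrac12\Gamma(s,s)+o_P(1),\qquad
\Xi_n=n^{-1/2}\Big\langle\sum_i(\partial_\vartheta\ell_i,z_i)\Big\rangle .
\tag{7}
$$
The same holds with $\zeta$ replaced by a convergent sequence.

Expansion (7) has two consequences. First, the matrix $J=\Gamma(\partial_\vartheta\ell,\partial_\vartheta\ell)$ is positive definite. Indeed, if $J\zeta=0$, then $P_{\vartheta+k\zeta/\sqrt n}$ and $P_\vartheta$ merge in total variation for every $k$. This contradicts the locally uniform $\sqrt n$-consistency of the moment estimate unless $\zeta=0$.

Second, apply (7) at both $\vartheta_n$ and $\vartheta_n+\zeta/\sqrt n$, and use the chain rule for likelihood ratios. This gives
$$
\Xi_n(\vartheta_n+\zeta/\sqrt n)=\Xi_n(\vartheta_n)-\Gamma\big((\partial_\vartheta\ell,z),\zeta\cdot\partial_\vartheta\ell\big)+o_P(1).
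\tag{8}
$$

**Lemma 1.** *The form $\mathcal I$ is nonsingular. With $r=z-V\nabla\ell$, we have*
$$
\Gamma(\varphi_*,w\cdot\mathbf s)=w_1,\qquad\Gamma(r,w\cdot\mathbf s)=0,\qquad\Gamma(r,z)=Q,
$$
$$
\Gamma(r,\varphi_*)=Q\lambda,\qquad\Gamma(z,\varphi_*)=\lambda,\qquad\Gamma(\varphi_*,\varphi_*)=v_* .
$$

*Proof.* Inspecting $\{a=0\}$ and then $\{a=1\}$ shows that the coordinates of $\mathbf s$ are linearly independent. Their span is generated by $\partial_\vartheta\ell$ and the functions $s_\Omega=z^\top\Omega\nabla\ell$ with $\Omega$ antisymmetric. By (6), $\beta(s_\Omega)=(-\Omega,0)$ and $\Gamma(s_\Omega,\cdot)=0$. Since $J\succ0$, the $s_\Omega$ form the whole null space of $\Gamma$ on this span.

Suppose that $\mathcal I((w,\Delta),(w',\Delta'))=kw_1'$ for all $(w',\Delta')$, and put $s=w\cdot\mathbf s+\frac12z^\top\Delta\nabla\ell$. Substitution in (6) gives $\beta(s)=(-\Delta/2,\Delta)$ and $\Gamma(s,w'\cdot\mathbf s)=kw_1'$.

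If $k=0$, then $s=s_\Omega$ for some $\Omega$. Comparing the two expressions for $\beta(s)$ gives $\Delta=\Omega=0$, and then $w=0$. So $\mathcal I$ is nonsingular. Taking $k=1$ handles the first two terms of $\varphi_*$.

Next, $\bar r=\omega$ and $\mathsf E[\bar u_\beta\mid\omega]=0$. Hence $\beta(r)=0$ and $\Gamma(r,s)=\mathsf E[\omega s]$. The remaining identities follow from $z=r+V\nabla\ell$ and $\nabla\ell=\gamma e_1\partial_{\mu_{\rm prop}}\ell+\lambda\,\partial_{\mu_{\rm out}}\ell$. ∎

### 4.3 Proof of Theorem 1

The estimator is invariant in law under rotations of the covariates. We may therefore take $O=W(W^\top W)^{-1/2}$, which is Haar distributed. The $x_i'$ are independent $N(0,I_p)$ vectors. The vector $U'=\sqrt n\,O^\top(\bar x-\mu_x)$ is standard Gaussian and independent of $(W,(x_i'))$.

Put $z_i=W^\top x_i'$ and $U_n=n^{-1/2}\sum_iz_i$. The index that generates $o_i$ is exactly
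$$
O^\top(x_i-\mu_x)=z_i+n^{-1/2}(d_n+E_nz_i),
$$
where
$$
d_n=U'-(W^\top W)^{-1/2}U_n,\qquad E_n=\sqrt n\big((W^\top W)^{-1/2}-I\big).
$$
Let $\tilde P_{n,\zeta}$ be the resulting law at the parameter $\vartheta_n+\zeta/\sqrt n$. Its density with respect to $P_{\vartheta_n}$, extended by an independent $U'$, is
$$
\exp\big(w_n\cdot\mathbf S_n-\tfrac12\mathsf E(w_n\cdot\mathbf s)^2\big)+o_P(1),\qquad \mathbf S_n=n^{-1/2}\sum_i\mathbf s_i .
\tag{9}
$$
Here $w_n$ is defined by $w_n\cdot\mathbf s=\zeta\cdot\partial_\vartheta\ell+(d_n+E_nz)\cdot\nabla\ell$, and is held fixed inside $\mathsf E$. Its first coordinate is $\zeta_1+\lambda\cdot d_n$.

Let $\Phi_n=n^{-1/2}\langle\sum_i\varphi_{*,i}\rangle$ and $\Upsilon_n=n^{-1/2}\langle\sum_ir_i\rangle$. By (5), $\langle\sum_is_{\Omega,i}\rangle=0$, so both are linear functions of $\Xi_n$. Also,
$$
E_n=-\frac{\sqrt n}{2p}\Big(N+\sum_iz_i\nabla\ell_i^\top\Big)+o_P(1).
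$$
By (CLT), all these variables have a joint Gaussian limit under $P_{\vartheta_n}$. We denote the limits by dropping $n$.

The limits $U,U',E,\mathbf S$ are mutually independent, because $U_n$ is centered given $W$ and $\mathbf S_n$ is centered given $W$ and the covariates. By Lemma 1,
$$
\Phi=\lambda\cdot U+\Phi_0,\qquad\Upsilon=QU+\Upsilon_0,
$$
where $(\Phi_0,\Upsilon_0,\mathbf S)$ is independent of $(U,U',E)$ and
$$
\operatorname{Var}\Phi_0=v_*-|\lambda|^2,\qquad\operatorname{Cov}(\Phi_0,w\cdot\mathbf S)=w_1,\qquad\operatorname{Cov}(\Upsilon_0,(\Phi_0,\mathbf S))=0 .
$$

The limit of the density (9) leaves the law of $(U,U',E)$ unchanged. Given these variables, it shifts $\Phi_0$ by $\zeta_1+\lambda\cdot(U'-U)$ and does not shift $\Upsilon_0$. Le Cam's third lemma therefore gives contiguity and, under $\tilde P_{n,\zeta}$,
$$
(\Phi_n,\Upsilon_n)\Rightarrow(\zeta_1+\lambda\cdot U'+\Phi_0,\ QU+\Upsilon_0).
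\tag{10}
$$
The first component is $N(\zeta_1,v_*)$ and is independent of the second.

It remains to insert $\tilde\vartheta$. The minimizer of $\Psi_\alpha$ is unique, so minimizers at nearby values of $(\vartheta,\alpha)$ converge to it. Hence the coefficients in (4) converge, and $\hat v\to v_*$.

For any deterministic $\vartheta_n'=\vartheta_n+O(n^{-1/2})$, equation (8) and Lemma 1 give
$$
\sqrt n(\mu_{{\rm out},n}'-\mu_{{\rm out},n})+\Phi_n(\vartheta_n')=\Phi_n(\vartheta_n)+o_P(1).
$$
By contiguity, this also holds under $\tilde P_{n,0}$. With probability arbitrarily close to one, $\tilde\vartheta$ is one of a bounded number of grid points of this form. Now apply (10) with $\zeta=0$. ∎

### 4.4 Proof of Theorem 2

By truncation, we may assume that $L$ is bounded. Average the risk over a Haar-distributed $O$ and over $\mu_x\sim N(0,k^2I)$, and let $k\to\infty$ with $n$ fixed. In total variation, $\bar x$ becomes independent of the centered covariates and the responses, with a law free of $\vartheta$. It thus suffices to consider randomized estimators based on $(x_i',o_i)_{i\le n}$ under $\tilde P_{n,\zeta}$, with $\vartheta_n=\vartheta$.

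The density of these data with respect to $P_\vartheta$ is the posterior mean of (9). By (5), the posterior means of $\mathbf S_n,U_n,E_n$ are linear functions of $\Xi_n$, up to $o_P(1)$. Uniform integrability and (CLT) then show that the experiments converge to the one in which $\Xi$ is observed under the limiting change of measure.

Use as coordinates for $\Xi$ its six score components and $\Upsilon$. As in Section 4.3, this vector is Gaussian with mean $(J\zeta,0)$ and a covariance that does not depend on $\zeta$. The covariance is nonsingular, since the law is absolutely continuous with respect to $N(0,\operatorname{diag}(J,Q))$.

The linear unbiased estimators of zero are therefore the linear functions of $\Upsilon$. By (10), $\Phi$ is unbiased for $\zeta_1$ and uncorrelated with them. So $\Phi$ is the generalized least squares estimator, and the $(1,1)$ entry of the inverse Fisher information is $v_*$.

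The Hájek–Le Cam theorem [19, Theorem 3.11.5] states that, in experiments converging to a Gaussian shift, the local minimax risk for a linear functional is at least the risk of that Gaussian estimator. This gives the claim. ∎

## 5 Discussion

We have identified the optimal variance for model (1) without assuming log-concavity of the link. Three limitations remain.

- **Excluded parameters.** We do not treat critical ratios, or linearly dependent coefficient vectors $\theta_{\rm prop},\theta_{\rm out}$. The consistency theorem of [6] does cover these cases.
- **Computation.** The posterior variance of $\sum_i\varphi_{*,i}$ is $O_P(n)$. An average over any diverging number of independent posterior draws can therefore replace the bracket in $\hat\mu$. For log-concave links the posterior is strongly log-concave, so standard samplers apply. For other links we make no computational claim.
- **Model dependence.** The bound and the estimator use Gaussian covariates, Gaussian noise, and knowledge of $\pi$ and $\Sigma$. Proposition 1(e), in particular, uses the shape of the outcome distribution.

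## Appendix A. The two-dimensional model

### A.1 Basic identities

For $V\succ0$, put $t=V^{-1}(z-\omega)$. Gaussian integration by parts gives
$$
g=\bar t=\overline{\nabla\ell},\qquad H=\overline{tt^\top}-V^{-1},\qquad\overline{z\nabla\ell^\top}=\omega g^\top+VH .
$$
Moreover, $\mathsf E[g\mid\omega]=0$, $\mathsf E[H\mid\omega]=0$, and
$$
\nabla g=H-gg^\top=\operatorname{Cov}(t\mid\omega,o)-V^{-1}\succ-V^{-1}.
$$

The matrix $\mathsf E[z\,(a,\,a\tanh y)]$ is triangular with positive diagonal. So there is a bounded function $\phi_0(o)\in\mathbb R^2$ with $\mathsf E[z\phi_0^\top]=I$. Since also $\mathsf E[g\phi_0^\top]=\mathsf E[\nabla\ell\,\phi_0^\top]=I$, the continuous function $A$ satisfies $I/C\preceq A\preceq CI$ on $\mathcal V$.

Let $\partial_\Delta$ denote differentiation in $V$ in the direction $\Delta$. The operator $\partial_\Delta-\frac12\operatorname{tr}(\Delta\nabla_\omega^2)$ annihilates $Z$ and $\nabla Z$. It maps $Z\log Z$ to $-\frac12Zg^\top\Delta g$, and $Zgg^\top$ to $-Z\nabla g\Delta\nabla g$. Integrating against the law of $\omega$ yields
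$$
\partial_\Delta h=\tfrac12\operatorname{tr}(\Delta A),\qquad\partial_\Delta A=-\mathsf E[\nabla g\,\Delta\,\nabla g].
\tag{11}
$$
Thus $h$ is $C^1$ on $\mathcal V$ and strictly increasing for $\preceq$.

A minimizer of $\Psi_\alpha$ is nonsingular because of the term $-\log\det V$. If it had an eigenvector $v$ with eigenvalue one, moving in the direction $-vv^\top$ would decrease $\Psi_\alpha$. So it is interior, and (3) follows. In particular, $V$, $Q$ and $A$ commute.

### A.2 Nonsingularity of $\mathcal G$

We show that $\mathcal G$ is positive definite on a four-dimensional subspace and negative definite on a three-dimensional one.

If $\mathcal G(c,0)=0$, then $c$ is antisymmetric and $\overline{z^\top c\nabla\ell}=0$. Gaussian convolution is injective, so $z^\top c\nabla\ell\equiv0$. On $\{a=0\}$ this forces $c=0$. Hence $\mathcal G$ is positive definite on $\{\Delta=0\}$.

For symmetric $L\ne0$, take $c=Q^{-1}L$ and $\Delta=-c-c^\top$. Then
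$$
\bar u_\beta=(Q^{-1}\omega-g)\cdot Lg-\operatorname{div}(Lg).
$$
Given $o$, the vector $\omega$ has a density $e^{-F}$ with $\nabla F=Q^{-1}\omega-g$. For a vector field $\xi$, two integrations by parts give
$$
\mathsf E(\xi\cdot\nabla F-\operatorname{div}\xi)^2=\mathsf E\big[\operatorname{tr}((\nabla\xi)^2)+\xi^\top\nabla^2F\,\xi\big].
$$
Here $\nabla^2F\prec Q^{-1}+V^{-1}=(QV)^{-1}$. Taking $\xi=Lg$ gives
$$
\mathsf E\bar u_\beta^2<\mathsf E\operatorname{tr}(L\nabla g\,L\nabla g)+\operatorname{tr}\big(L(QV)^{-1}LA\big).
$$
By (3),
$$
\tfrac\alpha2\operatorname{tr}(\Delta A\Delta A)=\operatorname{tr}\big(L(QV)^{-1}LA\big)+\alpha^{-1}\operatorname{tr}(LV^{-1}LV^{-1}).
$$
Subtracting and using (11), we get $\mathcal G(\beta)<-(2/\alpha)\,\partial_L^2\Psi_\alpha(V)\le0$, since $V$ is a minimizer.

### A.3 The moment estimate

This is a variant of the moment methods of [8, 9]. Let $\hat C_1$ and $\hat C_2$ be the unbiased sample cross-covariances of $x$ and $(a,ay)$ on the two halves of the sample.

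Use the sample means of $a$, $ay$ and $ay^2$, together with the $(1,1)$, $(1,2)$ and $(2,2)$ entries of $\hat C_1^\top\hat C_2$. Each column of $\hat C_k$ has covariance at most $CI/n$. Hence these six statistics have variance $O(1/n+p/n^2)$, locally uniformly in $\vartheta$. Writing $\mu=\mu_{\rm out}$, their expectations are
$$
\pi_0,\qquad\mu\pi_0+b\pi_1,\qquad\mu^2\pi_0+2\mu b\pi_1+b^2\pi_2+(\tau^2+\sigma^2)\pi_0,
$$
$$
\pi_1^2,\qquad\pi_1(\mu\pi_1+b\pi_2),\qquad(\mu\pi_1+b\pi_2)^2+\tau^2\pi_0^2 .
$$

We have $\pi_1>0$. The pair $(\pi_0,\pi_1)$ is the gradient of $(\mu_{\rm prop},\gamma)\mapsto\mathbb E\int_0^{\mu_{\rm prop}+\gamma G}\pi$, whose Hessian is positive definite. So this pair determines $(\mu_{\rm prop},\gamma)$. Next, $(\mu,b)$ solves a linear system with determinant $\pi_0\pi_2-\pi_1^2>0$. Then $\tau$ and $\sigma$ follow.

The inverse map is $C^1$, and applying it to the six statistics gives a locally uniformly $\sqrt n$-consistent estimate. This remains true under $P_\vartheta$. Given $W$, that model has the form (1) with parameter $\vartheta+O_P(n^{-1/2})$.

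### A.4 Proof of Proposition 1

Part (a) is contained in Proposition 2 below.

**(b)** By Prékopa's theorem, $0\preceq-\nabla g\preceq V^{-1}$, so $\mathsf E[\nabla g\,V\,\nabla g]\preceq A$. By (11), $A$ is decreasing and $k\mapsto kA(kV)$ is increasing.

Suppose that $V_1\not\preceq V_2$ both solve (3). Let $k<1$ be maximal with $kV_1\preceq V_2$. Then $V_2^{-1}\preceq I+\alpha A(V_1)/k\prec(kV_1)^{-1}$, which contradicts maximality.

**(c)** Let $F_0$ be the standard normal distribution function. Take
$$
\pi(\eta)=\tfrac14\big(1+F_0(\eta-k)+F_0(\eta+k)\big),\qquad\gamma=1,\qquad b=\mu_{\rm prop}=0 .
$$
Suppose that no ratio is critical. The minimizer is then continuous in $\alpha$, and it is diagonal by the symmetry $z_2\mapsto-z_2$. By (3), $q=Q_{11}$ moves continuously from $0$ to $1$ and satisfies $\alpha=q/((1-q)A_{11})$.

For diagonal $V$, we have $A_{11}=\mathsf E[\Pi'^2/(\Pi(1-\Pi))]$, where $\Pi(\omega_1)=\mathbb E\pi(\omega_1+\sqrt{1-q}\,G)$. This depends only on $q$, and it is of order $e^{-k^2/(2+q)}$ uniformly in $k$. For large $k$, the unique ratio with $q=1/4$ therefore exceeds the unique ratio with $q=3/4$. This contradicts the intermediate value theorem.

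**(d)** By (3), $V\to0$. Hence $\bar{\mathbf s}\to\mathbf s$ in $L^2$, while $H=\overline{\nabla^2f/f}$ stays bounded in $L^2$. The $\Delta$-block of $\mathcal I$ tends to $-\infty$. Thus
$$
w_1^*\to\big((\mathsf E\mathbf s\mathbf s^\top)^{-1}\big)_{11}=\frac{\sigma^2\pi_2}{\pi_0\pi_2-\pi_1^2}.
$$

**(e)** On $\{a=1\}$, the marginal density of $o$ is a Gaussian density in $y$ with mean $\mu_{\rm out}$, multiplied by $\Pi(y)=\mathbb E\pi(k_0+k_1y+k_2G)$. Here $k_1\ne0$ and $k_2>0$.

As $k_1y\to\infty$, the function $\Pi$ stays bounded below. Its derivatives in $\vartheta$ are $o(|y|)$, because $\pi'$ is integrable. So a marginal score in the direction $\zeta$ can vanish identically only if its Gaussian part does, which forces $\zeta_1=0$.

Hence some linear combination $\varphi(o)$ of marginal scores has covariance $\zeta_1$ with the score in every direction $\zeta$. Under $\vartheta+\zeta/\sqrt n$, the sum $n^{-1/2}\sum_i\varphi(o_i)$ converges to $N(\zeta_1,\mathsf E\varphi^2)$. Apply Theorem 2 to the local estimator $\mu_{\rm out}(\vartheta)+n^{-1}\sum_i\varphi(o_i)$. It gives $v_*\le\mathsf E\varphi^2$, which does not depend on $\alpha$. ∎

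## Appendix B. The posterior overlap

We work under $P_{\vartheta_n}$ with an infinite sequence of samples and indices $j\asymp n$. We write $X=O_L(\epsilon_n)$ if $\|X\|_r\le C_r\epsilon_n$ for every $r$ and all large $n$. Thus $W^\top W-I=O_L(n^{-1/2})$, and tame functions are $O_L(1)$. The event $|W|>2$ has exponentially small probability.

In this appendix only, we also allow side information $Y_R=pWR+\sqrt p\,B_R$ for $R\succeq0$. The rows of $B_R$ are independent $N(0,R)$ vectors, coupled to have independent increments as $R$ increases.

Let $\mathcal D_j$ be generated by $Y_R$ and the first $j$ samples, with posterior $\langle\cdot\rangle_j$. Put
$$
m_j=\langle W\rangle_j,\qquad Q_j=m_j^\top m_j,\qquad\delta=W-m_j,\qquad\rho_j=\mathbb E|m_{j+1}-m_j|^2 .
$$
Since $m_j$ is a martingale, $\sum_j\rho_j\le2$. Let $V_j$ be the projection of $I-Q_j$ onto $\mathcal V$. Superscripts $1,2$ denote independent posterior draws.

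### B.1 Two fluctuation estimates

**Lemma 2.** *(a) For any scalar or vector function $T$ of $(W,\mathcal D_j)$,*
$$
\mathbb E|\operatorname{Cov}_j(W,T)|^2\le C\,\mathbb E|\langle T\rangle_{j+1}-\langle T\rangle_j|^2+Cn^{-1}\|T\|_4^2 .
$$

*(b) We have*
$$
\mathbb E\langle|\delta^{1\top}\delta^2|^2\rangle_j+\mathbb E|m_j^\top\delta|^2\le C(\rho_{j-2}+\rho_{j-1}+\rho_j+1/n).
$$

*Proof.* With $\phi_0$ from Appendix A.1, Gaussian regression gives $\mathbb E[x_i\phi_0(o_i)^\top\mid W]=W+\mathfrak e$, where $|\mathfrak e|=O_L(n^{-1/2})$.

For scalar $T$ and a $\mathcal D_j$-measurable matrix $M$,
$$
\mathbb E\big[(\langle T\rangle_{j+1}-\langle T\rangle_j)\operatorname{tr}(M^\top x_{j+1}\phi_0(o_{j+1})^\top)\big]=\mathbb E\operatorname{tr}\big(M^\top\operatorname{Cov}_j(W+\mathfrak e,T)\big).
$$
The trace on the left has $L^2$ norm at most $C\|M\|_2$. Duality, followed by summation over the coordinates of $T$, proves (a). Taking $T=W$ bounds the first term of (b), because $\langle|\delta^{1\top}\delta^2|^2\rangle_j\le2|\operatorname{Cov}_j(W,W)|^2$.

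For the second term, we estimate $m_j^\top W$ by cross-validation. Let $m^{(i)}$ and $m^{(12)}$ be the posterior means with the indicated samples removed from $\mathcal D_j$. Put $\xi_i=x_i\phi_0(o_i)^\top-W-\mathfrak e$. Given $W$, the $\xi_i$ are independent and centered, and $\mathbb E[|M^\top\xi_i|^2\mid W]\le C|M|^2$ for fixed $M$.

In the expected inner product of $m^{(1)\top}\xi_1$ and $m^{(2)\top}\xi_2$, we may subtract $m^{(12)}$ from both means. Each term removed has conditional mean zero. Hence
$$
\mathbb E\Big|\frac1j\sum_im^{(i)\top}\xi_i\Big|^2\le C/j+C\rho_{j-2}.
$$
Also, $\mathbb E|m_j^\top W-m^{(i)\top}(W+\mathfrak e)|^2\le C(\rho_{j-1}+1/n)$.

So the $\mathcal D_j$-measurable matrix $j^{-1}\sum_im^{(i)\top}x_i\phi_0(o_i)^\top$ predicts $m_j^\top W$ with the stated mean squared error. The conditional mean $Q_j$ does at least as well, and $m_j^\top W-Q_j=m_j^\top\delta$. ∎

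Note also the identity
$$
\delta^\top\delta-(I-Q_j)=(W^\top W-I)-m_j^\top\delta-\delta^\top m_j .
\tag{12}
$$

**Lemma 3.** *Suppose that $\rho_{j-2}+\rho_{j-1}+\rho_j\to0$. Let $(x,z,o)$ be sample $j+1$, and put $\omega=m_j^\top x$. For tame $\varphi$,*
$$
\langle\varphi(z,o)\rangle_{j+1}-\bar\varphi(\omega,o)\to0\quad\text{in probability},
$$
*where the bar is computed at $V_j$. Moreover, $I(W;x,o\mid\mathcal D_j)=\mathbb Eh(V_j)+o(1)$.*

*Proof.* By Lemma 2 and (12), the Gram matrix of $(m_j,\delta^1,\delta^2)$ differs from $\operatorname{diag}(I-V_j,V_j,V_j)$ by $o_P(1)$.

Fix a value of $o$, and put $F(z)=\varphi(z,o)f(o\mid z)$. The average over $x$ of
$$
\big(\langle F(W^\top x)\rangle_j-\mathbb E_GF(\omega+V_j^{1/2}G)\big)^2
$$
is the posterior mean of a continuous function of this Gram matrix and $V_j$. That function vanishes at the block-diagonal matrix above, so the average tends to zero in probability.

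The actual response is tight and has bounded conditional density, so the convergence also holds at that response. Taking ratios proves the first claim, since $Z(o\mid\omega)$ is bounded below in probability.

The same argument gives $\log\langle f\rangle_j-\log Z\to0$. By Jensen's inequality and (A1),
$$
-C\le-\log\langle f\rangle_j\le C\big(1+y^2+\langle|W^\top x|^2\rangle_j\big).
\tag{13}
$$
This gives uniform integrability. Finally, the conditional law of $(\omega,z,o)$ approaches (2) at $V_j$, and the mutual information equals $\mathbb E[\ell-\log\langle f\rangle_j]$. ∎

### B.2 The limit of the overlap

**Proposition 2.** *Let $\vartheta_n\to\vartheta$. At most countably many ratios are critical. Suppose that $R=0$, that $j/p$ tends to a non-critical $\alpha$, and that $\rho_{j-2}+\rho_{j-1}+\rho_j\to0$. Then $Q_j\to Q$ in probability.*

*Proof.* **Step 1: Subsequential limits.** Let $i_n(\alpha,R)=I(W;\mathcal D_{\lfloor\alpha p\rfloor})/p$.

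In a linear Gaussian channel, mutual information is concave in the signal-to-noise matrix, with gradient one half of the minimum mean squared error matrix [15]. Hence $i_n$ is concave in $R$, with $2\nabla_Ri_n=I-\mathbb EQ_j$. This gradient decreases for $\preceq$ as $j$ or $R$ increases. The increments of $pi_n$ in $j$ are bounded, and they decrease because the samples are conditionally independent and identically distributed.

Along a subsequence, $i_n$ therefore converges locally uniformly to a Lipschitz function $i$. It is concave in $\alpha$ and in $R$ separately, and $i(0,R)=\frac12\log\det(I+R)$. Put $V^\circ=2\nabla_Ri$ wherever this exists.

**Step 2: Concentration.** Let $R\succ0$, suppose that $V^\circ(\alpha,R)$ exists, and let $j/p\to\alpha$. We claim that $V_j\to V^\circ$ in probability. Concavity gives $\mathbb EQ_j\to I-V^\circ$, so only concentration is needed. Define
$$
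F(R)=\log\mathbb E_{W'}\Big[e^{\operatorname{tr}(W'^\top Y_R)-p\operatorname{tr}(W'RW'^\top)/2}\prod_{i\le j}f(o_i\mid W'^\top x_i)\Big],
$$
where $W'$ is drawn from the prior.

We first show that $\operatorname{Var}F=O(n)$. Given $W$, apply the Efron–Stein inequality to the samples, using (13), and the Gaussian Poincaré inequality to $B_R$. This gives $\operatorname{Var}(F\mid W)=O_L(n)$.

The derivative of $\mathbb E[F\mid W]$ in a unit direction is the conditional covariance of $F$ with a score whose variance is at most $Cne^{C|W|^2}$. The Poincaré inequality for $W$, whose constant is $1/p$, then bounds the remaining variance by $Cn$.

Now fix $\Delta\succ0$, and let $Q_j^{(k)}$ be the overlap at $R+k\Delta$. By Itô's formula,
$$
F(R+\epsilon\Delta)-F(R)=\frac p2\int_0^\epsilon\operatorname{tr}(\Delta Q_j^{(k)})\,dk+O_{L^2}(\sqrt p).
$$
So the integral concentrates. The martingale property of the posterior mean gives
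$$
\mathbb E|Q_j^{(k)}-Q_j|\le C\big(\operatorname{tr}\mathbb E[Q_j^{(k)}-Q_j]\big)^{1/2}.
$$
By differentiability, the right side vanishes as $n\to\infty$ and then $k\to0$. Hence $\operatorname{tr}(\Delta Q_j)$ concentrates for every $\Delta\succ0$, which proves the claim.

Since $\sum_j\rho_j\le2$, Lemma 3 applies to all but $o(n)$ indices. Summing its conclusion gives
$$
\partial_\alpha i=h(V^\circ)\quad\text{almost everywhere}.
\tag{14}
$$

**Step 3: Joint concavity.** By the monotonicity properties in Step 1, all second distributional derivatives of $i$ are measures on $\{\alpha>0,\ R\succ0\}$. Thus $V^\circ$ has locally bounded variation.

The chain rule for a $C^1$ function of such a map [1, Theorem 3.96] states that $D(h(V^\circ))=\mathfrak b\cdot DV^\circ$. Here the bounded Borel function $\mathfrak b$ equals $\nabla h$ off the jump set, and equals the average of $\nabla h$ across the jump on it.

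By (14), the symmetric Hessian measure of $i$ therefore annihilates the vector $(1,-2\mathfrak b)$. Its $R$-block is negative semidefinite, so the whole Hessian is. Thus $i$ is jointly concave.

Put $\Psi_{\alpha,R}(V)=\Psi_\alpha(V)+\frac12\operatorname{tr}(RV)$, which is affine in $(\alpha,R)$. Fix $0\prec V\prec I$, and let generic points approach $(0,V^{-1}-I)$. By (14), the tangent planes of $i$ at these points converge to $\Psi_{\cdot,\cdot}(V)$. Hence $i\le\min_V\Psi_{\alpha,R}(V)$.

Conversely, evaluate the tangent plane at a generic point $(\alpha,R)$ at $(0,R')$. This gives
$$
i(\alpha,R)\ge\alpha h(V^\circ)+\tfrac12\operatorname{tr}(RV^\circ)+\tfrac12\big[\log\det(I+R')-\operatorname{tr}(R'V^\circ)\big].
$$
The supremum of the right side over $R'\succeq0$ is $\Psi_{\alpha,R}(V^\circ)$. So $V^\circ$ is a minimizer at generic points. By continuity, $i=\min_V\Psi_{\alpha,R}(V)$ everywhere, whichever subsequence was chosen.

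**Step 4: Removing the side information.** The concave function $i(\cdot,0)$ is differentiable outside a countable set. It is differentiable at every non-critical ratio, by Danskin's theorem. Fix a point $\alpha$ of differentiability. Every minimizer of $\Psi_\alpha$ then satisfies $h(V)=\partial_\alpha i(\alpha,0)$.

Take generic points $(\alpha_k,R_k)\to(\alpha,0)$ with $\alpha_k>\alpha$ and $R_k\succ0$, along which $V^\circ$ converges. Its limit $V_1$ minimizes $\Psi_\alpha$.

Let $j$ be as in the proposition; such sequences exist because $\sum_j\rho_j\le2$. By Jensen's inequality, $Q_j$ is dominated by the conditional expectation of the overlap at $(\alpha_k,R_k)$. By Step 2, every limit in law of $V_j$ is therefore almost surely $\succeq V_1$.

On the other hand, Lemma 3 and concavity in $j$ give $\mathbb Eh(V_j)\to\partial_\alpha i(\alpha,0)=h(V_1)$. Since $h$ is strictly increasing, $V_j\to V_1$ in probability. In particular, $V_1$ does not depend on the points chosen.

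Finally, let $V_2$ be any minimizer, and let $R\succ0$. Monotonicity of $V^\circ$ gives, as $\epsilon\to0$,
$$
\tfrac\epsilon2\operatorname{tr}(RV_2)\ge i(\alpha,\epsilon R)-i(\alpha,0)\ge\tfrac\epsilon2\operatorname{tr}(RV_1)-o(\epsilon).
$$
Thus $V_2\succeq V_1$. Since $h(V_2)=h(V_1)$, the two are equal. So every point of differentiability is non-critical. ∎

## Appendix C. Proof of Theorem 3

There is no side information in this appendix. Put
$$
S_l=\sum_{i\le l}s(z_i,o_i),\qquad M_l=\langle S_l\rangle_l,\qquad T_l=\sqrt p\,e^{\mathrm i\nu S_l/\sqrt p}.
$$
The frequency $\nu$ is uniform on $[0,1]$, independent of everything else, and included in the data. Since $\mathbb E[s(z_i,o_i)\mid W]=0$, the process $M_l$ is a martingale, and $S_l=O_L(\sqrt n)$ for $l\le2n$.

### C.1 Good sample sizes

The process $\langle T_l\rangle_l$ is bounded by $\sqrt p$, and its drift is $O_L(n^{-1/2})$ per step. Its squared increments over $l\le2n$ therefore have total expectation $O(n)$. Also $T_{l+1}-T_l=O_L(1)$. Hence
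$$
\epsilon_l=p\rho_l+\mathbb E|\langle T_l\rangle_{l+1}-\langle T_l\rangle_l|^2\qquad\text{satisfies}\qquad\sum_{l\le2n}\epsilon_l\le Cn .
$$

By Proposition 2, any subinterval of $(0,2\alpha)$ contains a compact set of non-critical ratios with positive measure. A positive fraction of the indices $j$ have $j/p$ within $1/p$ of this set. By averaging and passing to a subsequence, we find $j=j_n$ such that
$$
j/p\to\alpha'\ \text{ non-critical},\qquad\epsilon_{j-3}+\dots+\epsilon_j\le C .
\tag{15}
$$

In Sections C.2–C.4 we fix such a sequence and write $\alpha$ for $\alpha'$. Unsubscripted posterior quantities refer to $j$ samples, and the subscript "$-$" refers to $j-1$ samples. We write $(x,z,o)$ for sample $j$, and set $\omega=m_-^\top x$ and $\tilde T=T_--\langle T_-\rangle_-$. Define
$$
\mathsf C=\operatorname{Cov}(m^\top W,T),\qquad\mathsf B=\operatorname{Cov}(W^\top W,T),\qquad\chi=\mathrm i\nu\langle T\rangle/\sqrt p .
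$$

By Lemma 2, at both sample sizes, the quantities $\sqrt p\,m^\top\delta$, $\sqrt p\,\delta^{1\top}\delta^2$, $\operatorname{Cov}(W,T)$, $\mathsf C$ and $\mathsf B$ are bounded in $L^2$. By Proposition 2, both $Q_j$ and $Q_-$ tend to $Q$. Fix a small $\epsilon>0$, and let $\mathcal E$ be the event $\{|Q_--Q|\le2\epsilon\}$.

### C.2 The effect of one sample

**Stability.** Let $F=F(W,\mathcal D_-)$ be bounded in $L^2$. We claim that $\langle F\rangle-\langle F\rangle_-\to0$ in probability.

The difference equals $\operatorname{Cov}_-(F,f)/\langle f\rangle_-$. For fixed $o$, the average over $x$ of the squared modulus of the numerator is a two-replica posterior average. It pairs two centered copies of $F$ with a bounded continuous function of the Gram matrix of $(W^1,W^2)$. That Gram matrix converges to a constant, so the average tends to zero by the Cauchy–Schwarz inequality. We conclude as in Lemma 3.

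Apply the claim to $T_-/\sqrt p$, to the three functions $\sqrt p\,m_-^\top(W-m_-)$, $\sqrt p(W^\top W-I)$ and $S_-/\sqrt p$, and to their products with $T_-/\sqrt p$. Use also $(m-m_-)^\top\operatorname{Cov}(W,T)\to0$. It follows that
$$
\mathsf C,\ \ \mathsf B,\ \ \chi,\ \ \operatorname{Cov}(S,T)/p\quad\text{change by }o_P(1)\text{ when sample }j\text{ is removed}.
\tag{16}
$$

**Uniform integrability.** For tame $\varphi$, we claim that there is $r>1$ with
$$
\big\|\mathbf 1_{\mathcal E}\langle\varphi(z,o)\tilde T\rangle\big\|_r\le C .
\tag{17}
$$
The bracket equals $N_o/Z_o$, where $N_o=\operatorname{Cov}_-(\varphi f,T_-)$ and $Z_o=\langle f\rangle_-$. We may discard the events $|y|>n^{1/4}$ and $\langle|W|^2\rangle_->3$, whose probabilities decay faster than any power of $n$.

For fixed $o$,
$$
\mathbb E_x|N_o|^2=\big\langle\tilde T^1\,\overline{\tilde T^2}\,k_o(W^1,W^2)\big\rangle_-,
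$$
where the bar here denotes complex conjugation and $k_o=\mathbb E_x[(\varphi f)(W^{1\top}x,o)\,(\varphi f)(W^{2\top}x,o)]$.

The kernel $k_o$ depends only on the Gram matrix of $(W^1,W^2)$. It is bounded by $Ce^{-y^2/C}$ when $|W^1|,|W^2|\le2$. On $\mathcal E$, the matrix $\left(\begin{smallmatrix}I&Q_-\\Q_-&I\end{smallmatrix}\right)$ is uniformly nonsingular. Differentiating the Gaussian density shows that the first two derivatives of $k_o$ obey the same bound near this matrix.

Expand $k_o$ to first order there. Terms that depend on at most one replica vanish, because $\tilde T$ is centered. The only remaining linear term involves $\delta^{1\top}\delta^2$, and it contributes at most $Ce^{-y^2/C}|\operatorname{Cov}_-(W,T_-)|^2$.

The remainder contributes at most $Cpe^{-y^2/C}$ times the squared deviation of the Gram matrix, whose mean is $O(1/n)$. The region $|W|>2$ contributes an exponentially small amount. Thus, for $|y|\le n^{1/4}$,
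$$
\mathbb E[\mathbf 1_{\mathcal E}|N_o|^2]\le Ce^{-y^2/C}.
$$

By (13), $\mathbb E_xZ_o^{-k}\le Ce^{Cky^2}$ for small $k>0$. Since $o$ has conditional density $Z_o$, the $r$th moment in (17) is $\int\mathbb E[\mathbf 1_{\mathcal E}|N_o|^rZ_o^{1-r}]\,do$. Hölder's inequality bounds this for $r$ close to one.

**Linear response.** From $(\mathsf C,\mathsf B)$ define
$$
c=Q^{-1}\mathsf C,\qquad\Lambda=\mathsf B-\mathsf C-\mathsf C^\top,\qquad\Delta=\Lambda-Vc-c^\top V,\qquad\beta=(c,\Delta).
$$
Then $c+c^\top+\Delta=\mathsf B$. In model (2), put
$$
u_\beta=\omega^\top c\,t+\tfrac12\big(t^\top\Lambda t-\operatorname{tr}(\Lambda V^{-1})\big),\qquad\psi=\chi s+u_\beta .
$$
By Appendix A.1, the conditional mean of $u_\beta$ given $(\omega,o)$ is the function $\bar u_\beta$ of Section 4.1.

Let $F(z,\omega,o)$ be the product of a tame function and a bounded continuous function of $(\omega,o)$. We claim that, on $\mathcal E$,
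$$
\mathbb E[F\tilde T\mid\mathcal D_-]=\mathsf E[Fu_{\beta_-}]+o_{L^1}(1).
\tag{18}
$$
Here and below, $\beta$ and $\chi$ are held fixed inside $\mathsf E$.

Given $(W,\mathcal D_-)$, the vector $(\omega,z-\omega)$ is centered Gaussian. Its covariance has diagonal blocks $Q_-$ and $\delta^\top\delta$, and off-diagonal block $m_-^\top\delta$. The conditional mean of $F$ is a smooth function of this covariance near $\operatorname{diag}(Q,V)$. Expand it to first order at $\operatorname{diag}(Q_-,I-Q_-)$.

After multiplication by $\tilde T$, the remainder is $O(\sqrt p/n)$ in $L^1$. By (12), the posterior covariances of the two fluctuating blocks with $T_-$ are $\mathsf C_-$ and $\Lambda_-$. The score of the Gaussian density at $\operatorname{diag}(Q,V)$ in this direction is $u_{\beta_-}$. Since $Q_-\to Q$ and $\beta_-$ is bounded in $L^2$, this proves (18).

### C.3 Averaging over the sample

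Apply the first identity in (5), the second with $F=T-\langle T\rangle$, and the definition of $S$. We obtain
$$
\mathsf C=\frac1p\sum_i\langle\nabla\ell_i\rangle\operatorname{Cov}(z_i,T)^\top,
$$
$$
\mathsf B-\alpha\chi\,\mathsf E[z\nabla s^\top]=\frac1p\sum_i\operatorname{Cov}(z_i\nabla\ell_i^\top,T)+o_{L^1}(1),
$$
$$
\frac1p\operatorname{Cov}(S,T)=\frac1p\sum_i\operatorname{Cov}(s_i,T).
$$
The second line also uses the law of large numbers for $p^{-1}\sum_iz_i\nabla s_i^\top$.

Entrywise, each identity has the form $X=p^{-1}\sum_iX_i+o_{L^1}(1)$, where $X_i=\langle\varphi_i'\rangle\operatorname{Cov}(\varphi_i,T)$ with $\varphi,\varphi'$ tame. The left side $X$ is bounded in $L^2$ and stable by (16). We claim that
$$
Y:=X-\alpha\,\mathsf E[\bar\varphi'(\varphi-\bar\varphi)\psi]\to0\quad\text{in probability}.
\tag{19}
$$

Let $\Theta$ be the complex conjugate of $\mathbf 1\{|Q_j-Q|\le\epsilon\}\,Y/(1+|Y|)$. It is symmetric in the samples, so
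$$
\mathbb E[\Theta X]=(j/p)\,\mathbb E[\Theta X_j]+o(1).
$$
The event $\{\Theta\ne0\}\setminus\mathcal E$ has probability $O(1/n)$ by (15), while $X_j=O_L(\sqrt n)$. So we may restrict to $\mathcal E$. A Taylor expansion gives
$$
X_j=\langle\varphi'\rangle\Big\langle(\varphi-\langle\varphi\rangle)\big(\tilde T+\mathrm i\nu p^{-1/2}T_-s\big)\Big\rangle+O_L(n^{-1/2}).
$$

By (16), (17) and Hölder's inequality, we may replace $\Theta$ by its $\mathcal D_-$-measurable analogue $\Theta_-$. By Lemma 3 and (17), we may also replace $\langle\varphi'\rangle$ and $\langle\varphi\rangle$ by truncations of $\bar\varphi'(\omega,o)$ and $\bar\varphi(\omega,o)$. The error vanishes as $n\to\infty$ and the truncation level then grows.

Now condition on $\mathcal D_-$. The term containing $\tilde T$ is given by (18). For the other term, the law of $(\omega,z,o)$ given $(W,\mathcal D_-)$ converges to (2). Removing the truncation, we obtain
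$$
\mathbb E[\Theta X]=\alpha\,\mathbb E\Big[\Theta_-\,\mathsf E[\bar\varphi'(\varphi-\bar\varphi)\psi_-]\Big]+o(1).
$$
Using (16) once more gives $\mathbb E[\Theta Y]\to0$, which proves (19).

### C.4 Solving the response equations

Admissibility gives $\mathsf E[su_\beta]=0$ and $\mathsf E[z\nabla s^\top]=-\mathsf E[s\,z\nabla\ell^\top]$. Also $\mathsf E[z\nabla\ell^\top u_\beta]=0$. So the three instances of (19) read, up to $o_P(1)$,
$$
\mathsf CV^{-1}=\alpha\,\mathsf E[gt^\top(\psi-\bar\psi)],
\tag{20}
$$
$$
\mathsf B=-\alpha\,\mathsf E[(\omega g^\top+VH)\bar\psi],
\tag{21}
$$
$$
\operatorname{Cov}(S,T)/p=\alpha\big(\chi\,\mathsf Es^2-\mathsf E[\bar s\bar\psi]\big).
\tag{22}
$$

Integration by parts in $\omega$, with $(z,o)$ fixed, gives $\mathsf E\nabla_\omega F=\mathsf E[(Q^{-1}\omega-t)F]$. Apply it to $g(\psi-\bar\psi)$ and to $g\bar\psi$, and use $\nabla_\omega\psi=ct-V^{-1}c^\top\omega-V^{-1}\Lambda t$. This yields
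$$
\mathsf E[gt^\top(\psi-\bar\psi)]=\mathsf E[\bar\psi\,g\omega^\top]Q^{-1}-\mathsf E[\bar\psi H]-Ac^\top+A\Lambda V^{-1}.
$$
Insert this into (20), and eliminate $\mathsf E[\bar\psi g\omega^\top]$ by the transpose of (21). Multiplying on the right by $Q$ and using (3), we find
$$
\mathsf E[\bar\psi H]+\mathsf B/\alpha-\alpha A\Delta A=o_P(1).
\tag{23}
$$

Equations (21) and (23) say exactly that $\mathcal G(\beta,\beta')+\chi\,\mathsf E[\bar s\bar u_{\beta'}]=o_P(1)$ for all $\beta'$. Since $\mathcal G$ is nonsingular, $\beta=\chi\beta(s)+o_P(1)$. Then (22) becomes
$$
\operatorname{Cov}(S,T)/p=\alpha\kappa\chi+o_{L^1}(1),\qquad\kappa=\mathsf Es^2-\Gamma(s,s).
$$

For $\phi(\nu)=\langle e^{\mathrm i\nu(S-M_j)/\sqrt p}\rangle$, this reads $\phi'(\nu)=-\alpha\kappa\nu\,\phi(\nu)$, up to an error whose integral over $[0,1]$ tends to zero in $L^1$. Hence
$$
\sup_{\nu\in[0,1]}\big|\phi(\nu)-e^{-\alpha\kappa\nu^2/2}\big|\to0\quad\text{in probability}.
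\tag{24}
$$
Since $S_j/\sqrt p\Rightarrow N(0,\alpha\,\mathsf Es^2)$, the characteristic function of $M_j/\sqrt p$ converges on $[0,1]$ to $e^{-\alpha\Gamma(s,s)\nu^2/2}$. Its fourth moment is bounded, so
$$
\mathbb EM_j^2/p\to\alpha\,\Gamma(s,s).
\tag{25}
$$

### C.5 Returning to sample size $n$

Let $\alpha$ again denote the limit of $n/p$, and fix a small $\eta>0$. Along a further subsequence of any given subsequence, Section C.1 supplies good indices $j_1<n<j_2$ whose ratios $\alpha_1,\alpha_2$ lie within $\eta$ of $\alpha$.

The minimizer at $\alpha$ is unique, so the minimizers at $\alpha_1$ and $\alpha_2$ approach it as $\eta\to0$. Since $\mathcal G$ is nonsingular, the corresponding forms $\Gamma$ converge as well. By (25) and the martingale property,
$$
\limsup_n\frac1p\mathbb E|M_{j_2}-M_n|^2\le\lim_n\frac1p\big(\mathbb EM_{j_2}^2-\mathbb EM_{j_1}^2\big),
$$
and the right side tends to zero with $\eta$. Also $\mathbb E|S_{j_2}-S_n|^2/p\le C\eta+o(1)$.

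Use the tower property and (24) at $j_2$. Up to $L^1$ errors that vanish as $n\to\infty$ and then $\eta\to0$,
$$
\langle e^{\mathrm iS_n/\sqrt p}\rangle_n
\approx\mathbb E\big[\langle e^{\mathrm iS_{j_2}/\sqrt p}\rangle_{j_2}\,\big|\,\mathcal D_n\big]
\approx e^{-\alpha\kappa/2}\,\mathbb E\big[e^{\mathrm iM_{j_2}/\sqrt p}\,\big|\,\mathcal D_n\big]
\approx e^{-\alpha\kappa/2}e^{\mathrm iM_n/\sqrt p}.
$$
The initial subsequence was arbitrary. Replacing $s$ by $\sqrt{p/n}\,s$ completes the proof. ∎
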